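\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\poly}{\operatorname{poly}}

\title{Deterministic Edge Coloring in Linear Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A graph with $m$ edges and maximum degree $\Delta$ can be edge-colored greedily with $2\Delta-1$ colors, yet the fastest known deterministic algorithms for this task take $O(m\log\Delta)$ time. Bernshteyn and Dhawan gave a randomized linear-time algorithm and called deterministic linear-time edge coloring a major open problem. We resolve this problem on the word RAM. In deterministic $O(m)$ time, we color any multigraph with $2\Delta-1$ colors. For any fixed $\eps>0$, the same time suffices to color any simple graph with $(1+\eps)\Delta+O(1)$ colors, and any bipartite multigraph with $(1+\eps)\Delta$ colors. The algorithms adapt the overhead-free gradual rounding of Ghaffari and Jiang to a setting in which the instance does not shrink as it is rounded. A randomized variant of our scheme colors bipartite multigraphs with exactly $\Delta$ colors in $O(m\log\log m)$ expected time. This improves on the $O(m\log\Delta)$ bound of Cole, Ost, and Schirra whenever $\Delta$ is superpolylogarithmic in $m$.
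\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Context}

\paragraph{State of the Art.}
An edge coloring assigns colors to edges so that edges with a common endpoint get different colors. In a graph with $n$ vertices, $m$ edges, and maximum degree $\Delta$, the greedy algorithm uses $2\Delta-1$ colors. Unlike the greedy algorithms for maximal matching and vertex coloring, it does not run in linear time, since each edge has to search for a color that is free at both of its endpoints. The best known deterministic bound is $O(m\log\Delta)$, due to Bhattacharya, Chakrabarty, Henzinger, and Nanongkai~\cite{BCHN18} and to Sinnamon~\cite{Sin19}. For simple graphs, there are deterministic algorithms that use $(1+\eps)\Delta$ colors in $O(m\log n/\eps)$ time~\cite{EK24}, and $\Delta+1$ colors in $m2^{O(\sqrt{\log\Delta})}\log n$ time~\cite{ABB26}.

With randomness, linear time is possible for $(1+\eps)\Delta$ colors. This was shown for large $\Delta$ in~\cite{BCPS24,Ass25}, and for all $\Delta\ge1/\eps$ by Bernshteyn and Dhawan~\cite{BD24}. The latter authors describe deterministic linear-time edge coloring as ``a major open problem,'' and point out that it is open even for $2\Delta-1$ colors. This is the problem we settle.

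\paragraph{Optimal colorings.}
The bound $O(m\log\Delta)$ is also the record for coloring bipartite multigraphs with $\Delta$ colors, set by Cole, Ost, and Schirra~\cite{COS01} in 2001. Assadi et al.~\cite{ABB25} matched it with a randomized $(\Delta+1)$-coloring of simple graphs. They remark that they know of no faster algorithm even for coloring bipartite graphs with $\Delta+1$ colors.

\subsection{Our Results}

All algorithms in this paper are sequential and run on the standard word RAM.

\paragraph{The Greedy Bound.}
Our first result gives the optimal running time for $2\Delta-1$ colors.

\begin{theorem}[Multigraphs]\label{thm:multi}
A deterministic algorithm computes a $(2\Delta-1)$-edge coloring of any multigraph in $O(m)$ time. Moreover, for any $\eps\in(0,1/2]$, an edge coloring with at most $3(1+\eps)\lceil\Delta/2\rceil$ colors can be computed deterministically in $O(m\log(1/\eps))$ time.
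\end{theorem}

The leading constant $3/2$ cannot be lowered, as a triangle with $\Delta/2$ parallel edges on each side shows.

\paragraph{Near-Optimal Colorings.}
For bipartite multigraphs and for simple graphs, we get within a factor $1+\eps$ of the lower bound $\Delta$.

\begin{theorem}[Bipartite multigraphs]\label{thm:bip}
For any $\eps\in(0,1/2]$, a deterministic algorithm edge-colors any bipartite multigraph with at most $(1+\eps)\Delta$ colors in $O(m\log(1/\eps))$ time.
\end{theorem}

\begin{theorem}[Simple graphs]\label{thm:simple}
For any $\eps\in(0,1/2]$, there is a threshold $\Delta_0=\poly(1/\eps)$ such that a deterministic algorithm edge-colors any simple graph with $\Delta\ge\Delta_0$ with at most $(1+\eps)\Delta$ colors in $m\cdot\poly(1/\eps)$ time.
\end{theorem}

Using Theorem~\ref{thm:multi} when $\Delta<\Delta_0$, we get $(1+\eps)\Delta+\poly(1/\eps)$ colors for every simple graph. Unlike the randomized algorithm of~\cite{BD24}, ours does not remove the additive term for these bounded degrees.

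\paragraph{Exact Bipartite Coloring.}
Our last result, the only one that uses randomness, goes below $m\log\Delta$ with the optimal number of colors.

\begin{theorem}[Exact bipartite coloring]\label{thm:exact}
A Las Vegas algorithm computes a $\Delta$-edge coloring of any bipartite multigraph in $O(m\log\log m)$ expected time.
\end{theorem}

Theorems~\ref{thm:multi} and~\ref{thm:bip} are proved in Section~\ref{sec:split}, Theorem~\ref{thm:simple} in Section~\ref{sec:simple}, and Theorem~\ref{thm:exact} in Section~\ref{sec:exact}.

\subsection{Methods}

\paragraph{Classic work--Euler splitting.}
Euler tours split the edges into two subgraphs with about half the degree each, in linear time. Recursing on both halves, as proposed by Gabow~\cite{Gab76}, reduces edge coloring to constant degree. This recursion underlies~\cite{COS01,Sin19,EK24}. We view it as giving each edge an \emph{address} of about $\log\Delta$ bits, at the price of one pass over the graph per bit. Bernshteyn and Dhawan~\cite{BD24} note that the factor $\log\Delta$ seems unavoidable in such a reduction to constant degree. We carry out the reduction in $O(m)$ time.

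\paragraph{Rounding without overhead.}
Our starting point is the linear-work derandomization of Ghaffari and Jiang~\cite{GJ26}, which builds on Ghaffari and Grunau~\cite{GG25}. They also perform logarithmically many halving steps, and still spend only linear work. We take three ideas from them. First, require balance only on average, and enforce it by a quadratic potential over small groups. Second, let the losses of the steps form a geometric series, and take expensive steps only where the instance is small enough to pay for them. Third, pack many short counters into a word and update them by table lookup.

In their sampling problems, each step discards one of the two halves, so the instance shrinks by itself. An edge coloring has to keep both halves. It also needs a degree bound at every vertex, which average balance does not give. We overcome these two obstacles with two new subroutines.

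\paragraph{Two-sided bundling.}
We shrink the instance before rounding it. We partition the edges into bundles, and all edges of a bundle receive the same leading address bits. Each vertex should have few edges in any one bundle, and should still meet far fewer than $\Delta$ bundles. This is easy to arrange on one side of a bipartite graph. We arrange it on both sides with a constant number of radix sorts: one side numbers its edges, the other side sorts by these numbers and cuts the sorted lists into runs, and the first side then keeps only as many bits of its numbers as it needs. The bundled instance is smaller by a factor $\log\Delta$, so we can afford one pass over it per bit. The last $O(\log\log\Delta)$ bits are then chosen with packed counters. Labeling an edge by a pair of numbers picked by its endpoints goes back to Kuhn's defective edge coloring~\cite{Kuh09}. It is the sorting and the adaptive truncation that give the compression.

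\paragraph{Local repair.}
To pass from average balance to balance everywhere, we let the two ends of an edge hold different addresses, so that every vertex is balanced by construction. We then remove the disagreements one bit at a time along alternating paths. As in Duan, He, and Zhang~\cite{DHZ19}, a path is cut short by moving one of its edges to a leftover graph of small degree. Their cut point is random, while we cut at the first edge that the leftover graph can accept. The cost of each bit is charged to the disagreements seen so far, and these form a geometric series.

\paragraph{Simple graphs and exact colorings.}
For simple graphs, we decompose the constant-degree pieces into bipartite graphs. Karloff and Shmoys~\cite{KS87} use random vertex partitions for this purpose. We take the partitions from a code and assign edges to them by gradual rounding. For exact bipartite coloring, no leftover graph is allowed. There we choose the addresses at random, and repair them by flows in a sparse sample whose clusters are expanders.

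\section{Preliminaries}

\subsection{Model and Setting}

We use a RAM with words of $\Omega(\log m)$ bits and the usual arithmetic and bitwise operations. All lookup tables are built within the stated time bounds. Logarithms are in base $2$.

Multigraphs have no loops and are given as lists of edges, with parallel edges listed separately. We assume that there are no isolated vertices; otherwise, add $O(n)$ to the running times. Radix sort orders $O(m)$ tuples, each consisting of $O(1)$ integers of magnitude $\poly(m)$, in $O(m)$ time. In particular, given a partition of the edges, we can build all the resulting subgraphs in $O(m)$ total time, each with its non-isolated vertices numbered consecutively.

\subsection{Basic Tools}

The greedy algorithm colors a multigraph of maximum degree $d$ with $2d-1$ colors in $O(md)$ time. We also use the following result.

\begin{theorem}[Cole, Ost, and Schirra~\cite{COS01}]\label{thm:cos}
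A bipartite multigraph of maximum degree $d$ can be $d$-edge-colored deterministically in $O(m\log(d+1))$ time. A perfect matching of a regular bipartite multigraph can be found deterministically in $O(m)$ time.
\end{theorem}

By following Euler tours, we can orient any multigraph $G$ in linear time so that the in-degree and the out-degree of each vertex differ by at most $1$. We call this an \emph{Euler orientation}. Splitting each vertex into a copy for its outgoing edges and a copy for its incoming edges gives a bipartite multigraph $G^{\pm}$ on the same edge set, with maximum degree $\lceil\Delta/2\rceil$. A matching of $G^\pm$ has maximum degree at most $2$ in $G$.

\begin{lemma}[Euler splitting]\label{lem:euler}
In linear time, the edges of a multigraph can be colored red and blue so that the red and blue degrees of each vertex differ by at most $2$. For bipartite multigraphs, they differ by at most $1$.
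\end{lemma}

\begin{proof}
In the bipartite case, color each edge by its direction in an Euler orientation. In general, apply the bipartite case to $G^\pm$.
\end{proof}

\begin{lemma}[Vertex merging]\label{lem:merge}
Given a bipartite multigraph of maximum degree $\Delta$, we can merge vertices within each side, in $O(m)$ time, so that the maximum degree remains $\Delta$ and the new number of vertices satisfies $n\Delta\le6m$.
\end{lemma}

\begin{proof}
Scan each side, and start a new merged vertex whenever the degree of the current one would exceed $\Delta$. Two consecutive merged vertices have total degree more than $\Delta$. Hence each side ends with at most $2m/\Delta+1\le3m/\Delta$ vertices.
\end{proof}

Degree bounds and edge colorings of the merged graph remain valid in the original graph.

\section{Balanced Addresses}\label{sec:addr}

\subsection{Definition and Results}

Throughout this section, $G$ is a bipartite multigraph with sides $A$ and $B$, maximum degree $\Delta$, and $n\Delta\le6m$. Let $H=\lceil\log\Delta\rceil$ and $D=2^H$, so that $nD=O(m)$.

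\begin{definition}[Addresses and imbalance]
Suppose that each edge has an \emph{address} in $\{0,1\}^H$. For a string $z$, let $\deg(v,z)$ be the number of edges at $v$ whose address begins with $z$. For $1\le\ell\le H$, the \emph{imbalance} of bit $\ell$ is
\[
\beta_\ell=\sum_{v}\ \sum_{z\in\{0,1\}^{\ell-1}}\bigl|\deg(v,z0)-\deg(v,z1)\bigr|.
\]
\end{definition}

\begin{theorem}[Balanced addresses]\label{thm:addr}
In deterministic $O(m)$ time, we can compute addresses such that
\begin{equation}\label{eq:beta}
\beta_\ell=O\bigl(m\,2^{-(H-\ell)/4}\bigr)\qquad\text{for all }1\le\ell\le H.
\end{equation}
\end{theorem}

Since $\beta_\ell\le2m$ always holds, we may assume that $H$ exceeds a large constant. Let $P$ be the smallest power of two with $P\ge H^2$, and let $h_0=H-2\log P>0$. Note that $\beta_\ell$ depends only on the first $\ell$ bits of the addresses. We first choose $h_0$ bits using bundles, and then choose the remaining bits using tables.

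\subsection{Two-Sided Bundling}

\begin{lemma}[Two-sided bundling]\label{lem:bundle}
In deterministic $O(m)$ time, we can partition the edges into bundles such that every vertex
\begin{enumerate}
\item has at most $P$ incident edges in each bundle, and
\item has incident edges in at most $2(H+1)D/P$ bundles.
\end{enumerate}
\end{lemma}

\begin{proof}
\textbf{Construction.}
Each $u\in A$ gives its edges distinct $H$-bit numbers $i(e)$. Each $v\in B$ sorts its edges by $i(e)$, breaking ties arbitrarily, and cuts the sorted list into runs of $P$ consecutive edges. The last run may be shorter. Let $j(e)\in\{1,\dots,D/P\}$ be the index of the run that contains $e$.

Let $T=\log(D/P)$. For $0\le t\le T$, let $i_t(e)$ consist of the $t$ most significant bits of $i(e)$. At each $u\in A$, partition the edges into \emph{$t$-cells} according to the pair $(i_t(e),j(e))$. Each $t$-cell with $t<T$ is the union of at most two $(t+1)$-cells. Call a cell \emph{large} if it has more than $P$ edges. No $T$-cell is large, because the numbers $i(e)$ at $u$ are distinct. Let $t(e)$ be the smallest $t$ for which the $t$-cell of $e$ is not large. The \emph{label} of $e$ is
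\[
\bigl(t(e),\ i_{t(e)}(e),\ j(e)\bigr).
\]
A bundle consists of all edges of $G$ with a given label.

\textbf{Vertices of $B$.}
Edges at $v\in B$ with equal labels lie in one run, which gives the first property. Fix $t$. Along the sorted list of $v$, both $i_t(e)$ and $j(e)$ are nondecreasing, and each takes at most $D/P$ values. So the pair $(i_t(e),j(e))$ takes at most $2D/P$ values at $v$. Summing over the $T+1\le H+1$ values of $t$ gives the second property.

\textbf{Vertices of $A$.}
Edges at $u\in A$ with equal labels lie in one cell that is not large, which gives the first property. At most $D/P$ labels have $t=0$. For a fixed $t\ge1$, each label at $u$ names a $t$-cell inside a large $(t-1)$-cell. The large $(t-1)$-cells at $u$ are disjoint, so there are at most $D/P$ of them, and they account for at most $2D/P$ labels. Summing over $t$ again gives the second property.

\textbf{Running time.}
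One radix sort computes all values $j(e)$. A second one orders the edges by their endpoint in $A$, then by $j(e)$, and then by $i(e)$. Every cell is now an interval of the sorted array. Starting from the $0$-cells, split each large cell by a binary search on the next bit of $i(e)$, and label the edges of a cell once it is not large. There are at most $nTD/P$ large cells, and each costs $O(H)$ time. The total is $O(m+nDH^2/P)=O(m)$.
\end{proof}

\subsection{Rounding the Bundles}

\begin{lemma}[Leading bits]\label{lem:lead}
In deterministic $O(m)$ time, we can choose the first $h_0$ bits of all addresses so that \eqref{eq:beta} holds for all $\ell\le h_0$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:bundle}. All edges of a bundle will receive the same $h_0$ bits. Let $\mu(v,b)\le P$ be the number of edges of bundle $b$ at $v$. By radix sort, list the nonzero values $\mu(v,b)$ for each bundle. These lists have total length $O(nDH/P)=O(m/H)$.

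Suppose that each bundle $b$ has its first $\ell-1$ bits, denoted $z_b$. Set a counter $x(v,z)=0$ for every vertex $v$ and every $z\in\{0,1\}^{\ell-1}$. Process the bundles one at a time. For bundle $b$, choose $\sigma\in\{+1,-1\}$ with
\[
\sigma\sum_v\mu(v,b)\,x(v,z_b)\le0,
\]
and add $\sigma\mu(v,b)$ to each $x(v,z_b)$. The next bit of $b$ is $0$ if $\sigma=+1$, and $1$ otherwise.

This step increases $\sum_{v,z}x(v,z)^2$ by at most $\sum_v\mu(v,b)^2$. So at the end, the sum of squares is at most $P\sum_{v,b}\mu(v,b)=2mP$, and $x(v,z)=\deg(v,z0)-\deg(v,z1)$. There are $n2^{\ell-1}=O(m2^{-(H-\ell)})$ counters. By Cauchy--Schwarz,
\[
\beta_\ell=O\Bigl(m\sqrt{P\,2^{-(H-\ell)}}\Bigr)=O\bigl(m\,2^{-(H-\ell)/4}\bigr),
\]
where we used that $P\le2^{(H-\ell)/2}$ for $\ell\le h_0$.

Bit $\ell$ takes $O(m/H+n2^\ell)$ time, which sums to $O(m+nD)=O(m)$. The bits are copied from the bundles to the edges once, at the end.
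\end{proof}

\subsection{Finishing with Packed Counters}

\begin{lemma}[A block of bits]\label{lem:block}
Suppose that the first $a$ bits of all addresses are fixed, where $h_0\le a<H$. Let $r=H-a$ and $t=\min\{r,\lfloor\frac12\log H\rfloor\}$. In deterministic $O(m)$ time, we can choose the next $t$ bits so that \eqref{eq:beta} holds for $a<\ell\le a+t$.
\end{lemma}

\begin{proof}
For each vertex $v$ and each $z\in\{0,1\}^a$, divide the edges at $v$ with prefix $z$ into groups of size $2^r$ and at most one smaller group. Each edge lies in two groups, one at each endpoint. The number of groups is at most $n2^a+2m/2^r=O(m2^{-r})$.

\textbf{The potential.}
We process the edges one at a time and give each a string in $\{0,1\}^t$. For a group $g$, let $N_g(y)$ count the processed edges of $g$ whose new string begins with $y$. Define
\[
\Psi_s=\sum_g\ \sum_{y\in\{0,1\}^{s-1}}\bigl(N_g(y0)-N_g(y1)\bigr)^2,
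\qquad
\Psi=\sum_{s=1}^t2^{\lfloor s/2\rfloor}\Psi_s .
\]
Each edge takes the string that increases $\Psi$ the least.

Suppose that the edge took a uniformly random string instead. Fix $s$ and condition on the first $s-1$ bits. In each of the two groups of the edge, exactly one of the differences in $\Psi_s$ changes, by $+1$ or $-1$ with equal probability. Hence $\Psi_s$ grows by $2$ in expectation. The best string therefore increases $\Psi$ by at most $2\sum_s2^{\lfloor s/2\rfloor}=O(2^{t/2})$. Since $t\le r$, at the end we have $\Psi_s=O(m2^{(r-s)/2})$ for every $s$.

The sum $\Psi_s$ has $O(m2^{-(r-s)})$ terms. By the triangle inequality and Cauchy--Schwarz,
\[
\beta_{a+s}\le\sum_{g}\sum_{y\in\{0,1\}^{s-1}}\bigl|N_g(y0)-N_g(y1)\bigr|
=O\Bigl(\sqrt{m2^{-(r-s)}\cdot m2^{(r-s)/2}}\Bigr)=O\bigl(m2^{-(r-s)/4}\bigr).
\]
This is \eqref{eq:beta} for $\ell=a+s$.

\textbf{Running time.}
The \emph{state} of a group is the vector $(N_g(y))_{y\in\{0,1\}^t}$. It has at most $\sqrt H$ entries of $r+1=O(\log H)$ bits each, so two states fit in one word. The best string for an edge, and the new states of its two groups, depend only on the two current states. We tabulate this function by brute force in $2^{O(\sqrt H\log H)}=O(2^H)=O(m)$ time. After that, each edge costs one lookup.
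\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:addr}]
Apply Lemma~\ref{lem:lead}. The remaining $2\log P\le4\log H+2$ bits are covered by $O(1)$ applications of Lemma~\ref{lem:block}.
\end{proof}

\section{Degree Splitting and $(2\Delta-1)$-Edge Coloring}\label{sec:split}

\subsection{Definition and Results}

\begin{theorem}[Splitting to constant degree]\label{thm:split}
There is an absolute constant $C\ge1$ with the following property. Let $\eps\in(0,1/8]$, and let $G$ be a bipartite multigraph with $\Delta\ge C\eps^{-4}$. In deterministic $O(m)$ time, independent of $\eps$, we can partition the edges into $k$ classes and a leftover set $U$ such that:
\begin{itemize}
\item each class has maximum degree at most $d$, where $d=O(\eps^{-4})$ and $kd\le(1+\eps)\Delta$;
\item $U$ has maximum degree at most $2\eps\Delta$, and $|U|\le m/2$.
\end{itemize}
\end{theorem}

By Lemma~\ref{lem:merge}, we may assume that $n\Delta\le6m$, and we compute addresses by Theorem~\ref{thm:addr}. Let $h\ge0$ be the largest integer with $\Delta/2^h\ge C\eps^{-4}$. Set $k=2^h$ and $d=\lceil\Delta/k\rceil$. Then $d=O(\eps^{-4})$ and $\Delta\le kd\le\Delta+k\le(1+\eps)\Delta$.

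\begin{definition}[Placement]
Each edge consists of two \emph{half-edges}, one at each endpoint. Each vertex has $kd$ \emph{slots} $(z,s)$, where $z\in\{0,1\}^h$ and $s\in\{1,\dots,d\}$. A \emph{placement} puts the half-edges at each vertex into distinct slots of that vertex. An edge is \emph{$\ell$-inconsistent} if the strings $z$ of its two slots differ in bit $\ell$.
\end{definition}

We store the slots in an array of size $nkd=O(m)$, with pointers in both directions between slots and half-edges. If no edge is inconsistent in any bit, then the strings $z$ define $k$ classes of maximum degree at most $d$.

\subsection{From Addresses to a Placement}

\begin{lemma}[Initial placement]\label{lem:place}
In $O(m)$ time, we can compute a placement in which, for every $1\le\ell\le h$, at most $\beta_1+\dots+\beta_\ell$ edges are $\ell$-inconsistent.
\end{lemma}

\begin{proof}
For each vertex $v$, process the binary tree of strings of length at most $h$ from the leaves to the root. Node $z$ holds two linked lists: the unplaced half-edges at $v$ whose address begins with $z$, and the vacant slots of $v$ whose string begins with $z$. Match the two lists until one is empty, and pass the remainder to the parent by concatenation. Since $kd\ge\Delta$, every half-edge is placed by the time the root is done. The time is $O(kd)$ per vertex.

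If $|z|=\ell$, then node $z$ passes exactly $\max\{0,\deg(v,z)-kd/2^\ell\}$ half-edges to its parent. As $kd\ge\deg(v)$, the total number of half-edges passed up from depth $\ell$ is at most
\[
\gamma_\ell=\sum_v\sum_{z\in\{0,1\}^\ell}\Bigl|\deg(v,z)-\frac{\deg(v)}{2^\ell}\Bigr|.
\]
Every other half-edge gets a slot that agrees with its address in the first $\ell$ bits. So at most $\gamma_\ell$ edges are $\ell$-inconsistent. Finally, for $|z|=\ell-1$ and $c\in\{0,1\}$,
\[
\deg(v,zc)-\frac{\deg(v)}{2^\ell}
=\frac12\Bigl(\deg(v,z)-\frac{\deg(v)}{2^{\ell-1}}\Bigr)\pm\frac12\bigl(\deg(v,z0)-\deg(v,z1)\bigr).
\]
Thus $\gamma_\ell\le\gamma_{\ell-1}+\beta_\ell$, and $\gamma_0=0$.
\end{proof}

\subsection{Local Repair}

\begin{lemma}[Local repair]\label{lem:repair}
Suppose that we are given an integer $1\le q\le\Delta$ and a placement in which $\lambda_\ell$ edges are $\ell$-inconsistent. Let $\Lambda_\ell=\lambda_1+\dots+\lambda_\ell$. In deterministic time
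\[
O\Bigl(m+\frac{\Delta}{q}\sum_{\ell=1}^h\Lambda_\ell\Bigr),
\]
we can find a set $U$ of at most $2\Lambda_h$ edges with maximum degree at most $q$, and a placement of the other edges with no inconsistency.
\end{lemma}

\begin{proof}
First, list the $\ell$-inconsistent edges for every $\ell$. To do so, take the XOR of the two strings of each edge and enumerate its nonzero bits, using a table of size $k\le m$ for the lowest nonzero bit. This takes $O(m+\Lambda_h)$ time.

We start with $U=\emptyset$ and run rounds $\ell=1,\dots,h$. Round $\ell$ removes all $\ell$-inconsistencies and changes no other bit of any half-edge. Hence the lists for later rounds stay correct, apart from edges that have moved to $U$. Call a vertex \emph{saturated} if it has $q$ edges in $U$.

\textbf{The link graph.}
In round $\ell$, two slots $(z,s)$ and $(z',s)$ of one vertex are \emph{twins} if $z$ and $z'$ differ exactly in bit $\ell$. Let $\Gamma$ be the multigraph whose nodes are the edges outside $U$ at the start of the round, with one link for each pair of occupied twin slots. Each node has at most one link arising at its endpoint in $A$, and at most one arising at its endpoint in $B$. So $\Gamma$ is the union of two matchings, and its components are paths and even cycles. We do not build $\Gamma$, since the slot array gives the neighbors of a node in $O(1)$ time.

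\textbf{One round.}
Put the $\ell$-inconsistent edges outside $U$ into a queue, and call them \emph{initial}. While the queue is nonempty, remove an edge $e$ from it and do the following.
\begin{itemize}
\item If neither endpoint of $e$ is saturated, add $e$ to $U$.
\item Otherwise, mark $e$ as \emph{kept}, and enqueue those of its neighbors in $\Gamma$ that have not yet been enqueued in this round.
\end{itemize}
Then vacate the slots of the new edges of $U$. Properly color the kept nodes of $\Gamma$ with $0$ and $1$. Within its twin pair, move each half of each kept edge to the slot whose bit $\ell$ equals the color of the edge.

\textbf{Correctness.}
Every neighbor in $\Gamma$ of a kept edge is either kept or in $U$. So if a twin pair still has two occupants and one of them is kept, then both are kept, and their colors differ. The result is therefore a placement. Kept edges are now consistent in bit $\ell$. The other edges outside $U$ were never enqueued, so they were consistent in bit $\ell$ and have not moved. Moves within twin pairs affect no other bit. By construction, $U$ has maximum degree at most $q$.

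\textbf{Size of $U$ and running time.}
Consider a component of the subgraph of $\Gamma$ induced by the kept edges. Its earliest enqueued member is initial, since otherwise a kept neighbor would have enqueued it. Also, the component has at most two neighbors outside itself. Each edge added to $U$ is either initial or such a neighbor. Thus round $\ell$ adds at most $2\lambda_\ell$ edges to $U$, and $|U|\le2\Lambda_\ell$ at its end.

It follows that at most $4\Lambda_\ell/q$ vertices are saturated at that point. Every kept edge has a saturated endpoint, so at most $4\Lambda_\ell\Delta/q$ edges are kept. Therefore round $\ell$ takes $O(\Lambda_\ell\Delta/q+1)$ time.
\end{proof}

\subsection{Wrap Up}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Apply Lemma~\ref{lem:place}, and then Lemma~\ref{lem:repair} with $q=\lceil\eps\Delta\rceil\le2\eps\Delta$. The bound \eqref{eq:beta} grows geometrically with $\ell$. Hence $\lambda_\ell$ and $\Lambda_\ell$ are both $O(m2^{-(H-\ell)/4})$. Since $2^{H-h}\ge\Delta/2^h\ge C\eps^{-4}$, we get
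\[
\sum_{\ell=1}^h\Lambda_\ell=O\bigl(m2^{-(H-h)/4}\bigr)=O\bigl(\eps m/C^{1/4}\bigr),
\]
with a hidden constant independent of $C$. As $\Delta/q\le1/\eps$, the repair takes $O(m)$ time. For large enough $C$, we also have $|U|\le2\Lambda_h\le m/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bip}]
It suffices to use at most $(1+4\eps)\Delta$ colors for $\eps\le1/8$. If $\Delta<C\eps^{-4}$, apply Theorem~\ref{thm:cos}. Otherwise, apply Theorem~\ref{thm:split}, color the classes with disjoint palettes by Theorem~\ref{thm:cos}, and color $U$ recursively with fresh colors. By induction on $m$, the number of colors is at most
\[
(1+\eps)\Delta+(1+4\eps)\cdot2\eps\Delta\le(1+4\eps)\Delta .
\]
The time outside the recursive call is $O(m\log(1/\eps))$, and the number of edges halves in each call.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
Color $G^\pm$ with at most $(1+\eps)\lceil\Delta/2\rceil$ colors by Theorem~\ref{thm:bip}. Each color class has maximum degree at most $2$ in $G$, so the greedy algorithm colors it with $3$ colors in linear time. This proves the second statement. For $\eps=1/10$, it gives at most $1.65(\Delta+1)$ colors, which is at most $2\Delta-1$ when $\Delta\ge8$. When $\Delta\le7$, the greedy algorithm itself takes $O(m)$ time.
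\end{proof}

\section{Simple Graphs}\label{sec:simple}

\subsection{Definition and Results}

Fix $\eta\in(0,1/100]$. In this section, $Q$ is the smallest power of two with $Q\ge11/\eta^3$, and we set $K=Q^2$ and $d=Q^5$. Theorem~\ref{thm:bip} will reduce Theorem~\ref{thm:simple} to the following bounded-degree statement.

\begin{lemma}[Bounded degree]\label{lem:bounded}
A simple graph of maximum degree at most $d$ can be edge-colored with at most $(1+14\eta)d$ colors, deterministically, in $m\cdot\poly(d)$ time.
\end{lemma}

\subsection{Rounding to Bipartite Subgraphs}

\paragraph{Overview.}
We construct $K$ bipartitions of the vertices. Each edge lists the bipartitions that cut it and that are balanced around both of its endpoints. We then halve all the lists repeatedly, until each edge has a single entry left.

\begin{proof}[Proof of Lemma~\ref{lem:bounded}]
\textbf{The bipartitions.}
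We use the concatenation of Reed--Solomon and Hadamard codes, as in~\cite{AGHP92}. There are $Q^{11}>d^2$ polynomials of degree at most $10$ over $\mathbb F_Q$. Greedily give each vertex $v$ such a polynomial $p_v$, so that distinct vertices within distance two get distinct polynomials. Identify $\mathbb F_Q$ with $\mathbb F_2^{\log Q}$. For each of the $K$ \emph{symbols} $c=(x,y)\in\mathbb F_Q^2$, let
\[
\chi_v(c)=(-1)^{\langle p_v(x),y\rangle}.
\]
For distinct $u,v$ within distance two, the average of $\chi_u(c)\chi_v(c)$ over $c$ equals the fraction of points $x$ with $p_u(x)=p_v(x)$. It therefore lies in $[0,10/Q]$.

Let $\sigma_v(c)=\sum_{u\in N(v)}\chi_u(c)$. The average of $\sigma_v(c)^2$ is at most $d+10d^2/Q\le\eta^3d^2$. Call $c$ \emph{bad} for $v$ if $|\sigma_v(c)|>\eta d$. By Markov's inequality, at most $\eta K$ symbols are bad for $v$.

\textbf{The lists.}
The list of an edge $uv$ consists of the symbols $c$ with $\chi_u(c)\ne\chi_v(c)$ that are bad for neither endpoint. Its size is at most $K/2$, and at least $K/2-5K/Q-2\eta K\ge K/2-3\eta K$. Pad it to size $K/2$ with copies of an extra symbol $\bot$.

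The \emph{load} of a symbol at $v$ is its number of occurrences in the lists of the edges at $v$. The load of $\bot$ is at most $3\eta Kd$. A symbol that is bad for $v$ has load $0$. Since the graph is simple, any other symbol $c$ has load at most $(\deg(v)+|\sigma_v(c)|)/2\le(1+\eta)d/2$.

\textbf{Halving.}
Each edge pairs up the entries of its list arbitrarily, and keeps one entry from each pair as follows. A pair $\{\bot,\bot\}$ keeps $\bot$. For distinct symbols $c$ and $c'$, one of which may be $\bot$, apply Lemma~\ref{lem:euler} to the edges that have the pair $\{c,c'\}$. Red edges keep $c$, and blue edges keep $c'$.

Each symbol takes part in at most $K$ such splits. In each split, its count at a vertex is at most half its previous count plus $1$. So a load $x$ becomes at most $x/2+K$. After $\log(K/2)$ steps, every list has one entry, and an initial load $x$ has become at most $2x/K+2K$.

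\textbf{Coloring.}
The edges with final symbol $c\ne\bot$ form a bipartite graph, with sides given by the signs $\chi_v(c)$. Its maximum degree is at most $(1+\eta)d/K+2K$, and we color it by Theorem~\ref{thm:cos}. The edges with final symbol $\bot$ have maximum degree at most $6\eta d+2K$, and we color them greedily. With disjoint palettes, the number of colors is at most
\[
(1+\eta)d+2K^2+12\eta d+4K\le(1+13\eta)d+6d/Q\le(1+14\eta)d .
\]
Every step takes $m\cdot\poly(d)$ time.
\end{proof}

\subsection{Wrap Up}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Let $\eta=\eps/100$ and $\Delta_0=(d+2)/\eta$. Color $G^\pm$ with at most $(1+\eta)(\Delta+1)/2$ colors by Theorem~\ref{thm:bip}, and combine the color classes $d/2$ at a time. This partitions $G$ into at most $(1+\eta)(\Delta+1)/d+1$ simple graphs of maximum degree at most $d$. Color them with disjoint palettes by Lemma~\ref{lem:bounded}. For $\Delta\ge\Delta_0$, the number of colors is at most
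\[
(1+14\eta)\bigl((1+\eta)(\Delta+1)+d\bigr)\le(1+14\eta)(1+2\eta)\Delta\le(1+\eps)\Delta.
\]
Since $d=\poly(1/\eps)$, the time is $m\cdot\poly(1/\eps)$.
\end{proof}

\section{Exact Bipartite Coloring}\label{sec:exact}

\subsection{Definition and Results}

We show that a regular bipartite multigraph can be split into regular graphs of polylogarithmic degree in linear expected time.

\begin{theorem}[Exact splitting]\label{thm:exactsplit}
Let $G$ be a $\Delta$-regular bipartite multigraph, and let $L\ge\log m$ be an integer larger than a suitable absolute constant. Suppose that $k=2^h\ge2$ divides $\Delta$ and that $\Delta/k\ge L^{30}$. Then a Las Vegas algorithm partitions $G$ into $k$ spanning $(\Delta/k)$-regular subgraphs in $O(m)$ expected time.
\end{theorem}

We use the following result. Here $\operatorname{vol}(X)$ is the sum of the degrees of the vertices of $X$ in the whole input graph.

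\begin{theorem}[Saranurak and Wang~\cite{SW19}]\label{thm:sw}
Given a graph with $s$ edges and $\varphi\in(0,1)$, a randomized algorithm running in $O(s\log^4s/\varphi)$ time finds, with high probability, a partition of the vertices into clusters such that:
\begin{itemize}
\item $O(\varphi s\log^3s)$ edges join different clusters; and
\item for every cluster $Y$ and every $X\subseteq Y$, at least $\varphi\min\{\operatorname{vol}(X),\operatorname{vol}(Y\setminus X)\}$ edges join $X$ to $Y\setminus X$.
\end{itemize}
\end{theorem}

The statement extends to multigraphs: subdivide every edge, apply the theorem, and restrict the clusters to the original vertices. To check the second property for $X$, apply it to $X$ together with the subdivision vertices of its cluster that are adjacent to $X$.

\subsection{Random Addresses and Reserves}

Let $A$ and $B$ be the sides of $G$. Note that $m=n\Delta/2$ and $h\le L$. Set
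\[
p=L^{-8},\qquad\varphi=L^{-4},\qquad d_\ell=\Delta/2^\ell,\qquad\tau_\ell=d_\ell/(8L^{13}).
\]
Put each edge into a sample $S$ independently with probability $p$, and apply Theorem~\ref{thm:sw} to $S$. An edge of $G$ is \emph{inner} if its endpoints lie in the same cluster, and \emph{outer} otherwise.

Give each inner edge an independent uniform address in $\{0,1\}^h$. Also give each edge a \emph{release level} $\rho(e)$. It is $-1$ for outer edges, $h$ for inner edges outside $S$, and independent and uniform in $\{0,\dots,h-1\}$ for inner edges in $S$.

Consider a string $z$ of length $\ell<h$. Among the inner edges whose address begins with $z$, those with $\rho(e)>\ell$ form the \emph{fixed set} $F_z$, and those with $\rho(e)=\ell$ form the \emph{reserve} $R_z$. Orient an edge of $F_z$ from $A$ to $B$ if bit $\ell+1$ of its address is $0$, and from $B$ to $A$ otherwise. Let $b_z(v)$ be the in-degree minus the out-degree of $v$ in $F_z$. Since all these edges are inner, $b_z$ sums to zero over each cluster.

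\begin{lemma}[Good sample]\label{lem:sample}
With probability at least $1/2$, we have $|S|=O(pm)$, there are $O(m/L)$ outer edges, and the following hold for every string $z$ of length $\ell<h$.
\begin{enumerate}
\item Every vertex $v$ has $|b_z(v)|\le\tau_\ell$.
\item $R_z$ has maximum degree at most $4pd_\ell=32L^5\tau_\ell$.
\item For every cluster $Y$ and every $X\subseteq Y$ with $|X|\le|Y|/2$, at least $2\tau_\ell|X|$ edges of $R_z$ join $X$ to $Y\setminus X$.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Chernoff bound, all degrees in $S$ lie in $[p\Delta/2,2p\Delta]$ with probability $1-o(1)$. If a fixed vertex partition cuts $x\ge m/L$ edges of $G$, then it cuts fewer than $px/2$ edges of $S$ with probability at most $\exp(-pm/(8L))\le\exp(-nL^{21}/16)$. There are at most $n^n\le\exp(nL)$ partitions, so with probability $1-o(1)$ this happens for none of them. Condition on a sample with these two properties, and on a successful outcome of Theorem~\ref{thm:sw}. The clusters cut $O(\varphi pmL^3)=O(pm/L)$ edges of $S$, and hence $O(m/L)$ edges of $G$.

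Now consider the addresses and release levels. The value $b_z(v)$ is a sum of independent mean-zero variables in $\{-1,0,1\}$, with total variance at most $d_\ell$. By Bernstein's inequality, item~1 fails for a given pair $(z,v)$ with probability at most $2\exp(-\tau_\ell^2/(4d_\ell))=\exp(-\Omega(L^4))$. The degree of $v$ in $R_z$ has mean at most $2pd_\ell$, so item~2 fails for $(z,v)$ with probability $\exp(-\Omega(pd_\ell))$. There are at most $nk\le2^L$ such pairs.

In item~3, at least $\varphi p\Delta|X|/2$ edges of $S$ join $X$ to $Y\setminus X$. Each lies in $R_z$ independently, with probability $2^{-\ell}/h\ge2^{-\ell}/L$. The expected number in $R_z$ is thus at least $4\tau_\ell|X|$, and the failure probability is at most $\exp(-\tau_\ell|X|/2)\le\exp(-L^{17}|X|/16)$. A union bound over the strings $z$, and over the at most $n^s$ sets of each size $s\ge1$, completes the proof.
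\end{proof}

\begin{lemma}[Repair by flow]\label{lem:flow}
Suppose that items 1--3 of Lemma~\ref{lem:sample} hold for $z$. Given $b_z$ and $R_z$, in $O((|R_z|+n)L^6)$ time we can orient a subset of $R_z$ so that, together with $F_z$, it has equal in-degree and out-degree at every vertex.
\end{lemma}

\begin{proof}
In each cluster $Y$, view the edges of $R_z$ as undirected edges of capacity $1$. It suffices to find an integral flow with net outflow $b_z(v)$ at each $v\in Y$, and to orient the edges that carry flow along it. Attach a source to the vertices with $b_z(v)>0$ and a sink to those with $b_z(v)<0$, by arcs of capacity $|b_z(v)|$. Then run the blocking flow algorithm of Dinitz~\cite{Din70}.

At all times, the net flow from a vertex into $R_z$ has absolute value at most $\tau_\ell$. By item~3, each $X\subseteq Y$ with $|X|\le|Y|/2$ therefore has residual capacity at least $\tau_\ell|X|$ toward $Y\setminus X$, and at least as much in the other direction. An edge has residual capacity at most $2$. So by item~2, $X$ has at least $|X|/(64L^5)$ residual out-neighbors in $Y\setminus X$, and the same bound holds for in-neighbors.

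Thus every forward or backward residual ball of radius $O(L^6)$ contains more than half of $Y$, and any vertex of $Y$ reaches any other in $O(L^6)$ steps. Since $b_z$ sums to zero over $Y$, an augmenting path of length $O(L^6)$ exists until all demands are met. Each blocking flow increases the distance from the source to the sink, so there are $O(L^6)$ phases. Each phase takes linear time, because residual capacities inside $Y$ are at most $2$.
\end{proof}

\subsection{Wrap Up}

\begin{proof}[Proof of Theorem~\ref{thm:exactsplit}]
Assume first that the event of Lemma~\ref{lem:sample} holds. For $\ell=0,\dots,h$, we construct a partition of $G$ into spanning $d_\ell$-regular graphs $G_z$, indexed by $z\in\{0,1\}^\ell$. We maintain that an edge with $\rho(e)\ge\ell$ lies in $G_z$ exactly when its address begins with $z$. The other edges of $G_z$ are \emph{loose}, and we keep an explicit list of them. For $\ell=0$, the only graph is $G$.

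\textbf{One split.}
Let $|z|=\ell<h$. The graph $G_z$ consists of $F_z$, $R_z$, and its loose edges. Apply Lemma~\ref{lem:flow}. Each vertex now has an even number of oriented edges, and $d_\ell$ is even. So the unoriented edges of $G_z$ have even degree at every vertex, and an Euler orientation balances them exactly. Let $G_{z0}$ consist of the edges directed from $A$ to $B$, and let $G_{z1}$ consist of the others. Both graphs are $d_{\ell+1}$-regular, and the edges of $F_z$ follow their addresses, as required.

\textbf{Running time.}
Theorem~\ref{thm:sw} takes $O(pmL^4/\varphi)=O(m)$ time. We compute all values $b_z(v)$ in advance. For each vertex $v$, take a binary tree of counters of depth $h$. Record each inner edge at $v$ in the node given by the first $\rho(e)$ bits of its address. Up to a sign determined by the side of $v$, the value $b_z(v)$ is the difference between the subtree sums at $z0$ and $z1$. This takes $O(m+nk)=O(m)$ time, and no split needs to read its fixed set.

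The reserves are disjoint subsets of $S$, so all flows together take $O((|S|+nk)L^6)=O(m)$ time. Every loose edge is outer or lies in $S$. Hence the loose edges and reserves of level $\ell$ cost $O(m/L+n2^\ell)$ further time, which sums to $O(m)$ over the $h\le L$ levels. At the end, the edges with $\rho(e)=h$ are distributed by their addresses.

If a flow is infeasible or the $O(m)$ time budget is exceeded, we restart. Every completed attempt is correct, and the expected number of attempts is at most $2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Apply Lemma~\ref{lem:merge}, add vertices to equalize the two sides, and add edges between deficient vertices until the graph is $\Delta$-regular. This increases $m$ by only a constant factor. Let $L=\lceil\log m\rceil$, which we may assume to be large. If $\Delta<2L^{30}$, apply Theorem~\ref{thm:cos}. Otherwise, let $k\ge2$ be the power of two with $L^{30}\le\Delta/k<2L^{30}$.

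We first make the degree divisible by $k$. Start from a copy of $G$, and repeat the following step until its degree lies in $[k,2k)$: remove a perfect matching if the degree is odd, apply Lemma~\ref{lem:euler}, and keep the red half. The sizes decrease geometrically, so this takes $O(m)$ time by Theorem~\ref{thm:cos}. Color the resulting regular graph by Theorem~\ref{thm:cos} in $O(nkL)=O(m)$ time. Its color classes are perfect matchings of $G$. Remove $\Delta\bmod k$ of them from $G$, and give each its own color.

The remaining graph is regular of degree $k\lfloor\Delta/k\rfloor$, and $\lfloor\Delta/k\rfloor\ge L^{30}$. Split it by Theorem~\ref{thm:exactsplit}, and color the $k$ pieces with disjoint palettes by Theorem~\ref{thm:cos}. Their degree is less than $2L^{30}$, so this takes $O(m\log L)=O(m\log\log m)$ time. Exactly $\Delta$ colors are used in total.
\end{proof}

\end{document}
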